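# Quasimorphisms on contactomorphism groups from sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 6$, the identity component of the contactomorphism group of the cosphere bundle of $S^n$ carries infinitely many linearly independent homogeneous quasimorphisms. In particular, this group is not uniformly perfect. The quasimorphisms compare the actions of a contact isotopy on sheaves over fields of different characteristics.

## 1 Introduction

Let $V$ be a closed connected co-oriented contact manifold, and let $\mathrm{Cont}_0(V)$ be the identity component of its contactomorphism group. Rybicki [Ryb10] proved that every element of this group is a product of commutators. A group is *uniformly perfect* if a bounded number of commutators always suffices. The standard obstruction to this property is a non-zero homogeneous quasimorphism.

Givental's non-linear Maslov index [Giv90, Ben07] is a quasimorphism on the universal cover $\widetilde{\mathrm{Cont}}_0(\mathbb{R}P^{2n-1})$. Analogues exist for lens spaces and some other prequantization spaces [BZ15, Zap20, GKPS21]. They are non-zero on the loop given by the periodic Reeb flow, so they do not descend to $\mathrm{Cont}_0(V)$. For the standard spheres, and for many other contact manifolds, $\mathrm{Cont}_0(V)$ is known to be uniformly perfect [FPR18, CM18]. To our knowledge, the following question has remained open.

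**Question.** Is $\mathrm{Cont}_0(V)$ uniformly perfect for every closed contact manifold $V$? Can it carry a non-zero homogeneous quasimorphism?

In this paper, we answer both parts, with examples in every odd dimension at least $11$.

### 1.1 Main results

A *twisted sphere* is a closed manifold having a Morse function with exactly two critical points. Besides $S^n$, this includes every homotopy sphere of dimension at least $6$. Let $N$ be a closed connected manifold whose universal cover is a twisted sphere of dimension $n\ge2$. Examples are spheres, real projective spaces and lens spaces. We give the cosphere bundle $S^*N$ its standard contact structure.

We begin with quasimorphisms on the universal cover.

**Theorem 1.1** (see Theorem 3.6, Proposition 3.8 and Corollary 4.3). *Every field $\mathbf k$ determines a non-zero monotone homogeneous quasimorphism*
$$\mu_{\mathbf k}\colon \widetilde{\mathrm{Cont}}_0(S^*N)\to\mathbb R$$
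*of defect at most $4$. Its restriction to $\pi_1(\mathrm{Cont}_0(S^*N))$ does not depend on $\mathbf k$.*

Away from loops, the field matters.

**Theorem 1.2** (see Theorem 5.3). *Let $n\ge6$. For each prime $p$ there is an autonomous contact isotopy $\phi_p$ of $S^*N$ such that $\mu_{\mathbf k}(\phi_p)>0$ if $\operatorname{char}\mathbf k=p$, and $\mu_{\mathbf k}(\phi_p)=0$ otherwise. The differences*
$$\mu_{\mathbb F_p}-\mu_{\mathbb Q}\qquad(p\text{ prime})$$
*descend to linearly independent homogeneous quasimorphisms on $\mathrm{Cont}_0(S^*N)$.*

**Corollary 1.3** (see Corollary 5.4). *For $n\ge6$, the group $\mathrm{Cont}_0(S^*N)$ has elements of positive stable commutator length. It is not uniformly perfect, and its second bounded cohomology is infinite-dimensional.*

By contrast, the identity component of the diffeomorphism group of any closed odd-dimensional manifold is uniformly perfect [BIP08, Tsu08]. We do not know whether examples as in Corollary 1.3 exist in contact dimensions $3$, $5$, $7$ and $9$.

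### 1.2 Related work

Unbounded conjugation-invariant norms on contactomorphism groups or their universal covers were constructed in [San10, CS15, FPR18]. Such a norm does not by itself give a lower bound for commutator length. The manifold $S^*S^n$ is a prequantization of a quadric, and $S^*S^2=\mathbb RP^3$. Thus the existence part of Theorem 1.1 overlaps with earlier results, and may overlap with Floer-theoretic work on prequantization spaces announced by Albers–Shelukhin–Zapolsky. We do not compare these quasimorphisms with ours. Our main point is Theorem 1.2.

The construction uses the spherical twist of Seidel–Thomas [ST01] about the constant sheaf. It then passes from an almost total order to a quasimorphism, a mechanism studied in general by Ben Simon–Hartnick [BH11]. Lemma 3.3 plays the role that the field property and duality play in the work of Entov–Polterovich [EP03].

Non-vanishing is proved with Kuo's wrapping formula [Kuo23]. Asano [Asa24] used that formula to characterize heavy subsets of cotangent bundles by microsupports, and the criteria of Section 4 are contact counterparts of his.

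The use of a Moore space to single out a prime is due to Abouzaid–Seidel [AS10] and Lazarev–Sylvan [LS23]. The sheaf $G$ in Section 5 is a counterpart of their Lagrangian discs. Dependence of Hamiltonian spectral invariants on coefficients was studied by Kawamoto–Shelukhin [KSh24].

## 2 Preliminaries

For a manifold $X$, let $\mathrm{Sh}(X)$ be the unbounded derived $\infty$-category of sheaves of $\mathbf k$-vector spaces. We call its objects sheaves. All functors are derived, and $\operatorname{Hom}$ denotes morphisms in the homotopy category. We use the microlocal theory of [KS90]; see [RS18] and [Kuo23, §2] for the unbounded setting.

We write $\mathrm{SS}(F)\subset T^*X$ for the microsupport, and $\mathrm{SS}^\infty(F)\subset S^*X$ for the set of directions of its non-zero covectors. Thus $F$ is locally constant if and only if $\mathrm{SS}^\infty(F)=\emptyset$. For $x\in X$, we write $\mathbf k_x$ for the skyscraper sheaf and $H^i_x(F)=\operatorname{Hom}(\mathbf k_x,F[i])$ for local cohomology. A *$\Gamma$-isomorphism* is a morphism that induces an isomorphism on $\Gamma(X;-)$.

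### 2.1 Contact isotopies and quasimorphisms

A contact isotopy of $S^*X$ is generated by a Hamiltonian $h_t$ on the complement of the zero section in $T^*X$, positively homogeneous of degree one. We identify conic subsets of this complement with subsets of $S^*X$.

The group $\widetilde{\mathrm{Cont}}_0(S^*X)$ consists of isotopies starting at the identity, up to homotopy with fixed endpoints. Let $\phi_h$ be the class generated by $(h_t)_{t\in[0,1]}$. The kernel of the projection to $\mathrm{Cont}_0(S^*X)$ is the central subgroup $\pi_1(\mathrm{Cont}_0(S^*X))$ of loops.

Following [EP00], write $\phi\le\psi$ if $\phi^{-1}\psi$ is generated by a non-negative Hamiltonian. If $h_t\le h'_t$ for all $t$, then $\phi_h\le\phi_{h'}$.

A *quasimorphism* on a group is a real function $q$ whose *defect*
$$D(q)=\sup_{a,b}|q(ab)-q(a)-q(b)|$$
is finite. It is *homogeneous* if $q(a^j)=jq(a)$ for all $j\in\mathbb Z$. For every quasimorphism $q$, the limit $\lim_{j\to\infty}q(a^j)/j$ defines a homogeneous one. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements.

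### 2.2 Sheaf quantization of contact isotopies

**Theorem 2.1** (Guillermou–Kashiwara–Schapira [GKS12, §§3–4]; see also [Kuo23, §3]). *Let $X$ be closed. Each $\phi\in\widetilde{\mathrm{Cont}}_0(S^*X)$ determines, up to isomorphism, an exact autoequivalence $K_\phi$ of $\mathrm{Sh}(X)$. It preserves bounded complexes and has the following properties.*

1. *$K_{\phi\psi}\simeq K_\phi K_\psi$ and $\mathrm{SS}^\infty(K_\phi F)=\phi(\mathrm{SS}^\infty(F))$.*
2. *If $h_t$ and $dh_t$ vanish on $\mathrm{SS}^\infty(F)$ for all $t$, then $K_{\phi_h}F\simeq F$. In particular, $K_\phi\mathbf k_X\simeq\mathbf k_X$ for every $\phi$.*
3. *If $\phi\ge\mathrm{id}$ and $F$ is bounded, there is a $\Gamma$-isomorphism $F\to K_\phi F$.*

For an isotopy $(\phi_t)$, the sheaves $K_{\phi_t}F$ are the slices of one sheaf $\widetilde F$ on $X\times I$, where $I$ is an open interval containing $[0,1]$. Outside the zero section, its microsupport is
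$$\bigl\{\bigl(\phi_t(z),\,t,\,-h_t(\phi_t(z))\bigr)\ \big|\ z\in\mathrm{SS}(F)\text{ non-zero},\ t\in I\bigr\}.\tag{2.1}$$
Under the hypothesis of (2), the last coordinate vanishes, so $\widetilde F$ is constant along $I$.

**Lemma 2.2.** *Let $\gamma$ be a loop and let $x\in X$. Let $f$ be a smooth function with $f(x)=0$ and $df_x\neq0$. There is an integer $d$, independent of $\mathbf k$, such that*
$$\bigl(\Gamma_{\{f\ge0\}}K_\gamma\mathbf k_x\bigr)_x\simeq\mathbf k[d].$$

*Proof.* For $F=\mathbf k_x$, the set (2.1) is a smooth conic Lagrangian, and $F$ is simple in the sense of [KS90, §7.5]. The type of a sheaf is constant along a connected smooth Lagrangian, up to a shift given by an inertia index [KS90, Cor. 7.5.7]. It is also preserved, up to a specified shift, by the transverse restrictions to the slices $X\times\{t\}$ [KS90, Cor. 7.5.13]. These shifts depend only on the Lagrangian geometry.

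Hence $K_\gamma\mathbf k_x$ is simple along $T^*_xX\setminus\{0\}$, with a shift independent of $\mathbf k$. The graph of $df$ is transverse to $T_x^*X$, so the claim follows from the definition of a simple sheaf. ∎

We also need the quantization of the Euclidean geodesic flow.

**Example 2.3** ([GKS12, Ex. 3.10]). Let $D\subset\mathbb R^m$ be the open unit ball, and let $*$ denote convolution with proper supports. The functors $\mathbf k_{\overline D}*(-)$ and $\mathbf k_D[m]*(-)$ are mutually inverse autoequivalences of $\mathrm{Sh}(\mathbb R^m)$. They move $\mathrm{SS}^\infty$ by the geodesic flow for unit time, in opposite directions.

### 2.3 The wrapping formula

For a closed set $\Lambda\subset S^*X$, let $\mathrm{Sh}_\Lambda(X)$ be the full subcategory of sheaves with $\mathrm{SS}^\infty\subset\Lambda$.

**Theorem 2.4** (Kuo [Kuo23, Thm. 1.2 and §3.3]). *The inclusion $\mathrm{Sh}_\Lambda(X)\subset\mathrm{Sh}(X)$ has a left adjoint $\iota_\Lambda^*$, and*
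$$\iota^*_\Lambda F\simeq\operatorname*{colim}_w K_wF .$$
*The colimit is filtered. It is indexed by isotopies $w$ generated by non-negative Hamiltonians with compact support in $S^*X\setminus\Lambda$.*

## 3 Quasimorphisms from sheaves

From now on, $M$ is a twisted sphere of dimension $n\ge2$. Fix an orientation and a Morse function $f\colon M\to[-1,1]$ whose only critical points are the minimum $o$ and the maximum $o'$, with $f(o)=-1$ and $f(o')=1$.

### 3.1 Point-like sheaves

**Definition 3.1.** A sheaf $F\in\mathrm{Sh}(M)$ is *point-like* if it is a bounded complex and $\Gamma(M;F)\simeq\mathbf k$. For point-like sheaves, we write $F\preceq G$ if there is a $\Gamma$-isomorphism $F\to G$.

This is a preorder, and every skyscraper $\mathbf k_x$ is point-like. If $F$ is point-like, the spaces
$$\operatorname{Hom}(\mathbf k_M,F)=H^0(M;F),\qquad \operatorname{Hom}(F,\mathbf k_M[n])=H^0(M;F)^*$$
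are one-dimensional. The second equality is Verdier duality. It sends a morphism to the induced map $H^0(M;F)\to H^n(M;\mathbf k)=\mathbf k$.

Choose non-zero elements $s_F$ and $t_F$ of these two spaces. Define $SF$ and $S^{-1}F$, up to isomorphism, by the exact triangles
$$\mathbf k_M\xrightarrow{\,s_F\,}F\longrightarrow SF[1-n]\xrightarrow{+1},\qquad
S^{-1}F[n-1]\longrightarrow F\xrightarrow{\,t_F\,}\mathbf k_M[n]\xrightarrow{+1}.\tag{3.1}$$

**Lemma 3.2.** *The operations $S$ and $S^{-1}$ are mutually inverse, order-preserving bijections on isomorphism classes of point-like sheaves. Each $K_\phi$ acts on these classes, preserves $\preceq$, and commutes with $S$.*

*Proof.* Rotating the first triangle gives
$$F[n-1]\longrightarrow SF\xrightarrow{\ t\ }\mathbf k_M[n]\xrightarrow{\ \pm s_F[n]\ }F[n].\tag{3.2}$$
We have $\Gamma(M;\mathbf k_M)\simeq\mathbf k\oplus\mathbf k[-n]$. The long exact sequence therefore shows that $SF$ is point-like and that $t$ is an isomorphism on $H^0(M;-)$. So we may take $t_{SF}=t$, which gives $S^{-1}SF\simeq F$. In the same way, $S^{-1}F$ is point-like and the connecting morphism $\mathbf k_M\to S^{-1}F$ is non-zero. Hence $SS^{-1}F\simeq F$.

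Let $u\colon F\to G$ be a $\Gamma$-isomorphism. We may choose $s_G=u s_F$ and $t_F=t_Gu$. Completing to morphisms of triangles gives maps $SF\to SG$ and $S^{-1}F\to S^{-1}G$. They are $\Gamma$-isomorphisms by the five lemma.

Finally, $H^i(M;F)=\operatorname{Hom}(\mathbf k_M,F[i])$. Thus all these notions are expressed through the bounded derived category and the object $\mathbf k_M$, both of which $K_\phi$ preserves. ∎

The next lemma says that every point-like sheaf is comparable with $\mathbf k_o$, up to one twist.

**Lemma 3.3.** *Let $F$ be point-like.*

1. *If the germ of $s_F$ in $H^0(F_o)$ is non-zero, then $F\preceq\mathbf k_o$.*
2. *If this germ is zero, then $\mathbf k_o\preceq SF$.*

*Proof.* (1) Since $\mathbf k$ is a field, some morphism $F_o\to\mathbf k$ is non-zero on the germ. By adjunction it gives a $\Gamma$-isomorphism $F\to\mathbf k_o$.

(2) The morphism $s_F$ vanishes on a neighbourhood of $o$, so it induces zero on local cohomology at $o$. By (3.2), a generator of $H^n_o(\mathbf k_M)=\operatorname{Hom}(\mathbf k_o,\mathbf k_M[n])$ then factors as
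$$\mathbf k_o\longrightarrow SF\xrightarrow{\ t\ }\mathbf k_M[n].$$
The composite is non-zero on $H^0(M;-)$, because $H^n_o(\mathbf k_M)\to H^n(M;\mathbf k)$ is an isomorphism. Therefore $\mathbf k_o\to SF$ is a $\Gamma$-isomorphism. ∎

**Lemma 3.4.** *Let $F$ be point-like.*

1. *We have $\mathbf k_o\preceq S^jF$ for all large $j$.*
2. *For $j\ge0$, the space $\operatorname{Hom}(\mathbf k_o,S^{-j}F)$ injects into $H_o^{-j(n-1)}(F)$. In particular, it vanishes for all large $j$.*

*Proof.* (1) If $F$ lies in degrees at most $b$, then by (3.2) the sheaf $SF$ lies in degrees at most $\max(b-n+1,-n)$. So $S^jF$ lies in negative degrees for large $j$, and Lemma 3.3(2) applies.

(2) The triangle $\mathbf k_M\to S^{-1}F\to F[1-n]$ gives an exact sequence
$$H^i_o(\mathbf k_M)\to H^i_o(S^{-1}F)\to H_o^{i-(n-1)}(F).$$
The first term vanishes for $i\le0$. Iterating gives the injection. The last assertion holds because $F$ is bounded. ∎

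### 3.2 The quasimorphism

For a point-like sheaf $F$, set
$$\nu(F)=\max\{\,j\in\mathbb Z\mid S^j\mathbf k_o\preceq F\,\}.$$
This is an integer by Lemmas 3.2 and 3.4. The function $\nu$ is monotone for $\preceq$ and satisfies $\nu(SF)=\nu(F)+1$. Lemma 3.4(2) also gives $\nu(\mathbf k_o)=0$. For $\phi\in\widetilde{\mathrm{Cont}}_0(S^*M)$, put $\nu(\phi)=\nu(K_\phi\mathbf k_o)$.

**Lemma 3.5.** *For every $\phi$ and every point-like $F$,*
$$\nu(\phi)+\nu(F)\ \le\ \nu(K_\phi F)\ \le\ \nu(\phi)+\nu(F)+2 .$$

*Proof.* Let $j=\nu(F)$ and apply Lemma 3.3 to $S^{-j-2}F$. The second alternative would give $S^{j+1}\mathbf k_o\preceq F$, contradicting maximality. Hence
$$S^j\mathbf k_o\preceq F\preceq S^{j+2}\mathbf k_o .$$
Applying $K_\phi$ gives $S^jK_\phi\mathbf k_o\preceq K_\phi F\preceq S^{j+2}K_\phi\mathbf k_o$. Now apply $\nu$. ∎

**Theorem 3.6.** *For any point-like $F$, the limit*
$$\mu_{\mathbf k}(\phi)=\lim_{j\to\infty}\frac{\nu(K_{\phi^j}F)}{j}\tag{3.3}$$
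*exists and is independent of $F$. It defines a homogeneous quasimorphism on $\widetilde{\mathrm{Cont}}_0(S^*M)$ of defect at most $4$, and*
$$\nu(\phi)\le\mu_{\mathbf k}(\phi)\le\nu(\phi)+2.\tag{3.4}$$
*If $\phi\le\psi$, then $\mu_{\mathbf k}(\phi)\le\mu_{\mathbf k}(\psi)$.*

*Proof.* Lemma 3.5 with $F=K_\psi\mathbf k_o$ gives
$$0\le\nu(\phi\psi)-\nu(\phi)-\nu(\psi)\le2.\tag{3.5}$$
So $\nu$ is a quasimorphism. By Lemma 3.5 again, its homogenization is (3.3) for every $F$. Iterating (3.5) gives (3.4), and together they bound the defect by $4$.

If $\phi\le\psi$, Theorem 2.1(3) gives $\mathbf k_o\preceq K_{\phi^{-1}\psi}\mathbf k_o$. Applying $K_\phi$, we get $\nu(\phi)\le\nu(\psi)$. The relation $\le$ is bi-invariant, so the same holds for all positive powers of $\phi$ and $\psi$. ∎

**Example 3.7.** Let $(R_t)$ be the unit speed geodesic flow of the round sphere. By [GKS12, Ex. 3.11],
$$K_{R_\pi}\mathbf k_x\simeq\mathbf k_{S^n\setminus\{-x\}}[n]\simeq S\mathbf k_{-x}.$$
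Hence $K_{R_{2\pi}}\mathbf k_o\simeq S^2\mathbf k_o$, and $\mu_{\mathbf k}$ equals $2$ on the Reeb loop.

Now let $M\to N$ be a finite covering. Lifting isotopies is an order-preserving homomorphism $\widetilde{\mathrm{Cont}}_0(S^*N)\to\widetilde{\mathrm{Cont}}_0(S^*M)$. We denote the pull-back of $\mu_{\mathbf k}$ by the same symbol.

### 3.3 Values on loops

**Proposition 3.8.** *For $\gamma\in\pi_1(\mathrm{Cont}_0(S^*N))$, the number $\mu_{\mathbf k}(\gamma)$ does not depend on $\mathbf k$.*

*Proof.* The lift of $\gamma$ ends at a deck transformation, so a power of $\gamma$ lifts to a loop. By homogeneity we may assume $N=M$.

Fix $x\in f^{-1}(0)$ and let $d$ be the integer of Lemma 2.2. We show that
$$\nu(K_\gamma\mathbf k_x)=\Bigl\lfloor\frac d{n-1}\Bigr\rfloor-1.\tag{3.6}$$
The right side does not depend on $\mathbf k$. Applying (3.6) to all powers of $\gamma$ and using (3.3) then proves the proposition.

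Write $d=j(n-1)+e$ with $0\le e\le n-2$, and put $G=S^{-j}K_\gamma\mathbf k_x$. We must show $\nu(G)=-1$. The triangles (3.1) show that, modulo constant sheaves, $S$ acts as the shift $[n-1]$. Hence $G$ is locally constant on $M\setminus\{x\}$, and $(\Gamma_{\{f\ge0\}}G)_x\simeq\mathbf k[e]$.

Let $P=G_o$ and $A=\Gamma(M\setminus\{o'\};G)$. The set $\{f<0\}$ is a ball avoiding $x$, so $\Gamma(\{f<0\};G)\simeq P$. In $\{0\le f<1\}$, the covector $df$ lies in $\mathrm{SS}(G)$ only at $x$. The microlocal Morse lemma [KS90, §5.4] therefore gives the first of the triangles
$$\mathbf k[e]\to A\to P\xrightarrow{+1},\qquad P[-n]\to\mathbf k\to A\xrightarrow{+1}.$$
The second is the local cohomology triangle at $o'$. Together they give
$$H^i(P)\simeq H^i(A)\simeq H^{i-(n-1)}(P)\qquad\text{for }i\notin\{0,-1,-e,-e-1\}.$$
All four excluded values lie in $[1-n,0]$. Since $P$ is bounded, iterating upward gives $H^i(P)=0$ for $i\ge2-n$. Iterating downward gives $H^i(P)=0$ for $i\le-n$.

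In particular $H^0(G_o)=0$, so $\nu(G)\ge-1$ by Lemma 3.3(2). Also $H^i_o(G)=H^{i-n}(P)=0$ for all $i\le0$, so $\nu(G)\le-1$ by Lemma 3.4(2). ∎

## 4 Criteria for vanishing and non-vanishing

In this section, we relate the value of $\mu_{\mathbf k}$ to the sheaves microsupported in the zero set of a Hamiltonian.

**Proposition 4.1.** *Suppose that $h_t$ and $dh_t$ vanish on $\mathrm{SS}^\infty(E)$ for all $t$, where $E\in\mathrm{Sh}(M)$ is point-like. Then $\mu_{\mathbf k}(\phi_h)=0$.*

*Proof.* Theorem 2.1(2) gives $K_{\phi_h}E\simeq E$. Take $F=E$ in (3.3). ∎

**Theorem 4.2.** *Let $H\ge0$ be an autonomous contact Hamiltonian with zero set $\Lambda\subset S^*M$. Suppose that every object of $\mathrm{Sh}_\Lambda(M)$ is locally constant. Then $\mu_{\mathbf k}(\phi_H)>0$.*

*Proof.* Put $F=S^{-2}\mathbf k_o$ and $W=\iota^*_\Lambda F$. By assumption $W$ is locally constant. For every locally constant $L$, adjunction gives
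$$\operatorname{Hom}(W,L)\simeq\operatorname{Hom}(F,L).\tag{4.1}$$
Taking for $L$ the shifts of $\mathbf k_M$ and using Verdier duality, we obtain $\Gamma(M;W)\simeq\mathbf k$.

Next, choose $b$ such that $F$ lies in degrees at most $b$, and take $L=\tau_{>b}W$. The right side of (4.1) vanishes, so the truncation morphism $W\to\tau_{>b}W$ is zero. Thus $W$ is bounded above.

Let $P=W_o$. Since $M\setminus\{o'\}$ is a ball, the local cohomology triangle at $o'$ reads
$$P[-n]\to\mathbf k\to P\xrightarrow{+1}.$$
Hence $H^i(P)\simeq H^{i-(n-1)}(P)$ for $i\ge1$. As $P$ is bounded above,
$$H^0(W_o)=H^0(P)\simeq H^{n-1}(P)\simeq H^{2(n-1)}(P)\simeq\dots=0 .$$

By Theorem 2.4, $W$ is the filtered colimit of the sheaves $K_wF$. Stalks commute with filtered colimits, and so does $\Gamma(M;-)$ because $M$ is compact. A generator of $H^0(M;W)$ therefore comes from a class $s\in H^0(M;K_wF)$ for some $w$. Since $H^0(W_o)=0$, we may pass to a later $w$ and assume that the germ of $s$ at $o$ vanishes.

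The class $s$ is non-zero, so Lemma 3.3(2) gives
$$\mathbf k_o\preceq SK_wF\simeq S^{-1}K_w\mathbf k_o .$$
This means $\nu(w)\ge1$, and so $\mu_{\mathbf k}(w)\ge1$ by (3.4).

The Hamiltonian of $w$ has compact support in $\{H>0\}$. It is therefore at most $jH$ for some integer $j\ge1$, which gives $w\le\phi_H^j$. Monotonicity yields $\mu_{\mathbf k}(\phi_H)\ge1/j$. ∎

**Corollary 4.3.** *The quasimorphism $\mu_{\mathbf k}$ on $\widetilde{\mathrm{Cont}}_0(S^*N)$ is non-zero.*

*Proof.* Apply Theorem 4.2, with $\Lambda=\emptyset$, to the lift of a positive autonomous Hamiltonian on $S^*N$. ∎

## 5 Dependence on the characteristic

Throughout this section, $n\ge6$, $m=n-1$, and $p$ is a prime. We construct one closed set to which Proposition 4.1 applies when $\operatorname{char}\mathbf k\ne p$, and Theorem 4.2 applies when $\operatorname{char}\mathbf k=p$.

### 5.1 A local model

Consider the map from the closed unit disc in $\mathbb C$ to $\mathbb C^2$ given by
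$$\zeta\longmapsto\bigl(\zeta^p,\ (1-|\zeta|^2)\zeta\bigr).$$
It identifies two distinct points exactly when they lie on the boundary and have the same $p$-th power. Its image is thus a compact semialgebraic copy of the Moore space $S^1\cup_pe^2$ in $\mathbb R^4\subset\mathbb R^{m-1}\subset S^{m-1}$.

Let $U\subset S^{m-1}$ be a compact neighbourhood of it with smooth boundary and the same homotopy type. Then
$$\widetilde H^*(U;\mathbf k)\ne0\iff\operatorname{char}\mathbf k=p.\tag{5.1}$$

Choose a smooth function $\rho\colon S^{m-1}\to(0,\infty)$ having $1$ as a regular value and satisfying $\{\rho\ge1\}=U$. Put
$$B=\{r\theta\mid\theta\in S^{m-1},\ 0\le r\le\rho(\theta)\}\subset\mathbb R^m .$$
Fix a diffeomorphism $g$ of $\mathbb R^m$ with $g(\overline D)=B$, and define
$$\Psi(F)=\mathbf k_D[m]*g_*(\mathbf k_{\overline D}*F),\qquad G=\Psi(\mathbf k_0)=\mathbf k_D[m]*\mathbf k_B .$$

By Example 2.3, $\Psi$ is an autoequivalence of $\mathrm{Sh}(\mathbb R^m)$. Both $\Psi$ and $\Psi^{-1}$ preserve compactness of supports and commute with tensor product by complexes of vector spaces. Moreover, $\Psi$ moves $\mathrm{SS}^\infty$ by a contactomorphism $\psi$ that does not depend on $\mathbf k$. Set
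$$\Sigma=\psi(S_0^*\mathbb R^m)=\mathrm{SS}^\infty(G).$$
By the Künneth formula, $\Gamma(\mathbb R^m;G)\simeq\mathbf k$.

**Lemma 5.1.** *There is a compact set $Z\subset\mathbb R^m\setminus\{0\}$, independent of $\mathbf k$, with the following properties.*

1. *If $\operatorname{char}\mathbf k\ne p$, then $G$ is supported in $Z$. In particular, $\Sigma$ lies over $Z$.*
2. *If $\operatorname{char}\mathbf k=p$, then every $G'\in\mathrm{Sh}_\Sigma(\mathbb R^m)$ supported in $Z$ is zero.*

*Proof.* Let $D_y$ be the open unit ball centred at $y$. Then
$$G_y\simeq\Gamma_c(B\cap D_y;\mathbf k)[m].$$
Up to the shift, this computes the cohomology of the pair $(B,B\setminus D_y)$.

The set $B\setminus D_0$ retracts radially onto $U$. Since $1$ is a regular value of $\rho$, the sphere $\partial D_0$ is transverse to $\partial B$. So $B\setminus D_y$ has the homotopy type of $U$ for all $y$ in an open neighbourhood $O$ of $0$. As $B$ is contractible,
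$$H^i(G_y)\simeq\widetilde H^{\,i+m-1}(U;\mathbf k)\qquad(y\in O).\tag{5.2}$$
Take $Z=(B+\overline D)\setminus O$. Assertion (1) follows from (5.1) and (5.2).

For (2), the sheaf $\Psi^{-1}G'$ has compact support and is locally constant on the connected set $\mathbb R^m\setminus\{0\}$. It therefore vanishes on that set, and equals $\mathbf k_0\otimes Q$ for a complex of vector spaces $Q$. Hence $G'\simeq G\otimes Q$. Since $0\notin Z$, we have $G_0\otimes Q=0$. But $G_0\ne0$ by (5.1) and (5.2), so $Q=0$. ∎

To turn the support condition into a condition on $\mathrm{SS}^\infty$, we place $G$ on a hyperplane. Write $\mathbb R^n=\mathbb R^m_y\times\mathbb R_t$, with dual coordinates $(\eta,\sigma)$, and let $i(y)=(y,0)$. Let $\Lambda\subset S^*\mathbb R^n$ be the set of directions of the non-zero covectors $(y,0;\eta,\sigma)$ such that
$$y\in Z,\qquad\text{and either }\ \eta=0\ \text{ or }\ (y,\eta)\in\Sigma .$$
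This set is compact and does not depend on $\mathbf k$.

**Proposition 5.2.**

1. *If $\operatorname{char}\mathbf k\ne p$, then $i_*G$ is a compactly supported bounded object of $\mathrm{Sh}_\Lambda(\mathbb R^n)$ with global sections $\mathbf k$.*
2. *If $\operatorname{char}\mathbf k=p$, then every object of $\mathrm{Sh}_\Lambda(\mathbb R^n)$ is locally constant.*

*Proof.* Assertion (1) follows from Lemma 5.1(1) and the microsupport estimate for proper direct images [KS90, Prop. 5.4.4].

For (2), let $F\in\mathrm{Sh}_\Lambda(\mathbb R^n)$. It is locally constant outside $Z\times\{0\}$. Let $q(y,t)=y$. For $J=(-1,1]$ and for $J=[-1,1)$, put
$$G_J=q_!\bigl(F\otimes\mathbf k_{\mathbb R^m\times J}\bigr),\qquad\text{so that}\qquad (G_J)_y\simeq\Gamma_c\bigl(\{y\}\times J;F\bigr).$$
A locally constant sheaf on a half-open interval has no compactly supported cohomology. Hence $G_J$ is supported in $Z$.

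Over $|t|<1$, the sheaf $F\otimes\mathbf k_{\mathbb R^m\times J}$ has the same microsupport as $F$. Over $t=\pm1$, its microsupport lies in $\{\eta=0\}$, because $F$ is locally constant there. The direct image estimate therefore gives $\mathrm{SS}^\infty(G_J)\subset\Sigma$. By Lemma 5.1(2), $G_J=0$ for both choices of $J$.

It follows that, for every $y$, the restriction
$$\Gamma(\{y\}\times[-1,1];F)\longrightarrow F_{(y,t)}\tag{5.3}$$
is an isomorphism for $t=\pm1$. Since $F$ is locally constant for $t\ne0$, the same holds for $0<|t|\le1$. For the same reason, restriction from $[-1,1]$ to $[-\varepsilon,\varepsilon]$ is an isomorphism. So (5.3) is also an isomorphism for $t=0$.

By proper base change, the restriction of $F$ to $\mathbb R^m\times[-1,1]$ is pulled back from $\mathbb R^m$. It is locally constant along $t=1$, hence on the whole slab. Thus $F$ is locally constant. ∎

### 5.2 Quasimorphisms on $\mathrm{Cont}_0(S^*N)$

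Choose a chart $\mathbb R^n\subset N$. Its preimage in $M$ is a finite disjoint union of copies of $\mathbb R^n$. Regard $\Lambda$ as a compact subset $\Lambda_p\subset S^*N$. Let $H_p\ge0$ be an autonomous contact Hamiltonian whose zero set is $\Lambda_p$, and put $\phi_p=\phi_{H_p}$.

**Theorem 5.3.** *We have $\mu_{\mathbf k}(\phi_p)>0$ if $\operatorname{char}\mathbf k=p$, and $\mu_{\mathbf k}(\phi_p)=0$ otherwise. The functions*
$$\delta_p=\mu_{\mathbb F_p}-\mu_{\mathbb Q}$$
*descend to linearly independent homogeneous quasimorphisms on $\mathrm{Cont}_0(S^*N)$.*

*Proof.* Let $\widetilde\Lambda_p\subset S^*M$ be the zero set of the lift of $H_p$. Since $H_p\ge0$, the differential of this lift also vanishes on $\widetilde\Lambda_p$.

Suppose $\operatorname{char}\mathbf k\ne p$. Place $i_*G$ in one lift of the chart and extend it by zero. By Proposition 5.2(1), this is a point-like object of $\mathrm{Sh}_{\widetilde\Lambda_p}(M)$. Proposition 4.1 gives $\mu_{\mathbf k}(\phi_p)=0$.

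Suppose $\operatorname{char}\mathbf k=p$. An object of $\mathrm{Sh}_{\widetilde\Lambda_p}(M)$ is locally constant outside the lifts of $Z\times\{0\}$. By Proposition 5.2(2), it is also locally constant on each lift of the chart. Theorem 4.2 gives $\mu_{\mathbf k}(\phi_p)>0$.

By Proposition 3.8, each $\delta_p$ vanishes on the central subgroup $\pi_1(\mathrm{Cont}_0(S^*N))$. Being additive on commuting elements, it descends to $\mathrm{Cont}_0(S^*N)$. Finally, $\delta_p(\phi_p)>0$ and $\delta_{p'}(\phi_p)=0$ for $p'\ne p$. This proves linear independence. ∎

**Corollary 5.4.** *The time-one map of each $\phi_p$ has positive stable commutator length in $\mathrm{Cont}_0(S^*N)$. Hence this group is not uniformly perfect. Moreover, $H^2_b(\mathrm{Cont}_0(S^*N);\mathbb R)$ is infinite-dimensional.*

*Proof.* Let $a$ be the time-one map. The defect of $\delta_p$ is at most $8$, so $|\delta_p|\le16r$ on any product of $r$ commutators. The commutator length of $a^j$ is therefore at least $j\,\delta_p(a)/16$.

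The space of homogeneous quasimorphisms modulo homomorphisms embeds in second bounded cohomology. The group is perfect [Ryb10], so it has no non-zero homomorphism to $\mathbb R$. The last assertion now follows from Theorem 5.3. ∎
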